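\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amssymb,mathtools}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sG}{\mathsf{G}}
\DeclareMathOperator{\av}{av}

\title[Six-vertex model and level statistics]{Six-vertex model and level statistics.\\ Absence of level repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this work we prove that the energy levels of the XXZ spin chain do not repel. More precisely,
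in a fully resolved symmetry sector and after averaging over an arbitrarily short interval of
anisotropies, the fraction of level spacings below $s$ mean spacings is bounded below by a positive
multiple of $s$ in the thermodynamic limit. Wigner-Dyson statistics is therefore excluded for almost
every anisotropy. The same holds for the XYZ chain and for the magnetized Heisenberg chain with a
flux. For the six-vertex transfer matrix at small spectral parameter we bound the averaged pair
correlation from below by exactly its Poisson value. The proofs use the non-linear differential
equations obeyed by the spectrum and a single conserved charge. Bethe ansatz equations are not needed.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction} \label{sec:INTRO}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The most common practical test of quantum integrability is to look at the gaps between neighboring
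energy levels. The levels of a generic many-body Hamiltonian are expected to repel like those of a
random matrix, and the levels of an integrable one are expected not to. The six-vertex model and its
Hamiltonian limit, the XXZ chain, provide the standard example of the second behavior. As far as we
know, it has not been proved for them.

\subsection{Transfer matrix diagonalization}
The spectrum of these models is described by the Bethe ansatz and by Baxter's functional relations
\cite{Bax82}. Galleas \cite{Gal17} recast the spectral problem in terms of non-linear differential
equations and their conserved quantities, and suggested that such a description might give access to
the eigenvalues without Bethe ansatz equations. All these methods characterize the eigenvalues one at
a time. However, a symmetry sector of a chain of length $L$ contains exponentially many levels, and
questions about neighboring levels require comparing unrelated solutions with exponential precision.

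\subsection{Level statistics}
Berry and Tabor \cite{BT77} conjectured that generic integrable systems have \emph{Poisson} level
statistics. The fraction of spacings below $s$ mean spacings is then of order $s$, whereas it is
$O(s^2)$ for the \emph{Wigner-Dyson} laws. Poisson statistics has been observed numerically in spin
chains \cite{PZB93, HA93} and in transfer matrices of vertex models \cite{MAM97}. The best known
theorems concern the pair correlation of spectra given by explicit quadratic forms
\cite{Sar97, Mar03, EMM05}. Lutsko \cite{Lut26} recently treated the Sutherland model with three
particles in this way.

Absence of repulsion is not a formal consequence of integrability. There are commuting families of
matrices whose levels repel \cite{SSY16}, and Pozsgay \cite{Poz26} has found Wigner-Dyson statistics
in special sectors of a homogeneous Yang-Baxter integrable chain.

\subsection{Level dynamics}
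As functions of a parameter, the eigenvalues of a Hermitian matrix obey the non-linear equations of
Pechukas and Yukawa \cite{Pec83, Yuk85}. In integrable models levels of the same symmetry are seen to
cross \cite{HL71}. Yuzbashyan, Altshuler and Shastry \cite{YAS02} attributed this to
parameter-dependent conserved charges, and discussed the suppression of repulsion through the dynamics
of two levels. At least one crossing is known to occur for maximal commuting families, while smaller
families need not have any \cite{OY11}. A connection between level dynamics, integrability and
ballistic transport was proposed in \cite{CZP95}.

\subsection{This work}
We consider a local Hamiltonian $H(\theta)$ with a local conserved charge $Q(\theta)$. Let
$\kappa\in[0,1]$ be the squared correlation coefficient of $\partial_\theta H$ and $Q$ at infinite
temperature, after removing their components along $H$. It is a ratio of the kind appearing in
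Mazur's bound \cite{Maz69, ZNP97} and is obtained by a finite computation. For $L\to\infty$, in a
symmetry sector of dimension $D$ and on average over any interval of values of $\theta$ on which
$\kappa>0$, we prove that:
\begin{itemize}
\item the fraction of spacings below $s$ is at least $\kappa s/9$ for $0<s<2$
(Theorem \ref{spacing});
\item the pair correlation is everywhere at least $\varrho(\kappa)$ times the Poisson one, where
$\varrho$ is explicit, positive, and $\varrho(1)=1$ (Theorem \ref{pair});
\item the number of exact level crossings is at least of order $D^2$ (Theorem \ref{cross}).
\end{itemize}
These results apply to the nearest-neighbor XXZ and XYZ Hamiltonians as functions of the anisotropy,
and to the magnetized XXZ chain with any fixed $\Delta\neq0$ as a function of the flux. The constant
$\varrho$ is $1-O(1/|\Delta|)$ for the XXZ chain at large anisotropy. It is exactly $1$ for the
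six-vertex transfer matrix as a function of a small spectral parameter.

Our bounds are one-sided. They exclude repulsion but not additional clustering, so we do not prove
the full Berry-Tabor conjecture for these models.

The mechanism is the following. Levels with different values of $Q$ drift with different mean
velocities and must pass through each other. They could still avoid being close most of the time by
passing very fast, and a convexity estimate shows that they cannot. The only statistical input is a
central limit theorem.

\subsection{Outline}
In Section~\ref{sec:MODEL} we describe the models and their symmetry sectors, and prove the central
limit theorem. Section~\ref{sec:DYN} introduces the differential equations for the spectrum. Spacings
are treated in Section~\ref{sec:SPAC}, and pair correlations and crossings in Section~\ref{sec:PAIR}.
These three sections are model independent. Their results are specialized in Section~\ref{sec:6V}.
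Concluding remarks are given in Section~\ref{sec:CONCL}, and Appendix~\ref{app:Q} derives the charges
we use.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Six-vertex model's algebraic formulation} \label{sec:MODEL}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We work on $(\C^2)^{\otimes L}$ with $L$ even and periodic boundary conditions. The Pauli matrices at
site $n$ are denoted by $\sigma^x_n,\sigma^y_n,\sigma^z_n$.

\subsection{Transfer matrix} \label{sec:TM}
Fix $\Delta\in\R$. For small $x$ let $\mathsf{a}(x)\coloneqq\Delta x+\sqrt{1+(\Delta^2-1)x^2}$ and
\begin{equation} \label{tmat}
\mathcal{R}(x)\coloneqq\begin{pmatrix}\mathsf{a}(x)&0&0&0\\0&x&1&0\\0&1&x&0\\0&0&0&\mathsf{a}(x)\end{pmatrix},
\qquad
\T(x)\coloneqq\mathrm{tr}_0\,\mathcal{R}_{01}(x)\cdots\mathcal{R}_{0L}(x)\;.
\end{equation}
These are symmetric six-vertex weights with anisotropy $\Delta$, and transfer matrices with the same
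$\Delta$ commute \cite[Ch.~9]{Bax82}. For real $x$ the adjoint $\T(x)^\dagger$ is the mirror image of
$\T(x)$. It is also the transfer matrix with the weights $\mathsf{a}(x)$ and $x$ exchanged. Hence the
$\T(x)$ are diagonal in a common orthonormal basis. The matrix $\mathcal{R}(0)$ is the permutation and
$\T(0)$ is a translation.

\subsection{Local charges}
An operator is \emph{extensive} if it is the sum of the $L$ translates of a Hermitian density which
has finite support and does not depend on $L$. The XYZ Hamiltonian is
\begin{equation} \label{ham}
H\coloneqq\sum_n\mathfrak{h}_n\;,\qquad
\mathfrak{h}_n\coloneqq\sum_{a=x,y,z}J_a\,\sigma^a_n\sigma^a_{n+1}\;,
\end{equation}
and the XXZ chain is the case $(J_x,J_y,J_z)=(1,1,\Delta)$. The operator $H$ commutes with
\begin{align}
Q_3&\coloneqq\sum_n\sum_{a,b,c}J_aJ_b\,\epsilon_{abc}\,\sigma^a_n\sigma^c_{n+1}\sigma^b_{n+2}\;,\label{Q3}\\
Q_4&\coloneqq\sum_n\Big[\sum_{a,b,c,d,e}J_dJ_aJ_b\,\epsilon_{dae}\epsilon_{abc}\,
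\sigma^d_n\sigma^e_{n+1}\sigma^c_{n+2}\sigma^b_{n+3}+\mathfrak{s}_n-\mathfrak{g}_n\Big]\;,\label{Q4}
\end{align}
where $\mathfrak{s}_n\coloneqq J_xJ_yJ_z\sum_a\sigma^a_n\sigma^a_{n+2}$ and
$\mathfrak{g}_n\coloneqq\sum_{a\neq b}J_aJ_b^2\,\sigma^a_n\sigma^a_{n+1}$. See \cite{GM95} and
Appendix~\ref{app:Q}.

\subsection{Symmetry sectors}
Consider the group generated by the translation, the reflection and the operators
$F^x\coloneqq\prod_n\sigma^x_n$ and $F^z\coloneqq\prod_n\sigma^z_n$.

\begin{defi}[Sectors]
For each $L$ choose a subgroup $\Gamma_L$ and a one-dimensional character $\vartheta_L$ of it. A
sector of \emph{type I} is the space on which every $\gamma\in\Gamma_L$ acts as $\vartheta_L(\gamma)$.
In a sector of \emph{type II} we also impose $\sum_n\sigma^z_n=m_LL$, where $m_L\to m\in(-1,1)$. In
that case $\Gamma_L$ must lie in the group generated by the translation, the reflection and, if
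$m_L=0$, the flip $F^x$. An operator is \emph{admissible} if it commutes with $\Gamma_L$, and with
$\sum_n\sigma^z_n$ for type II.
\end{defi}

Thus magnetization, momentum, parity and spin reversal can all be resolved. From now on we fix a
sequence of sectors of one type, and set $m_L=m=0$ for type I. We write $D$ for the dimension of the
sector, $\tau$ for the normalized trace on it, and $\|A\|_k\coloneqq\tau(|A|^k)^{1/k}$.

\subsection{Fluctuations}
Let $\omega_m$ be the product state with one-site density matrix $(1+m\sigma^z)/2$, and put
$\widehat{A}\coloneqq L^{-1/2}\big(A-\omega_{m_L}(A)\big)$. A \emph{word} is a product, over distinct
sites, of the letters $\sigma^+$, $\sigma^-$ and $\zeta\coloneqq\sigma^z-m$. Expand the density of an
admissible extensive operator $A$ in words. Let $A^\circ$ be obtained by deleting the constant and,
for type II, the one-letter words. We define
\begin{equation} \label{cov}
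\langle A,B\rangle\coloneqq\sum_{n\in\mathbb{Z}}\omega_m(A^\circ B^\circ_n)\;,\qquad
|A|^2_m\coloneqq\langle A,A\rangle\;,
\end{equation}
where $B^\circ_n$ is the translate of $B^\circ$ by $n$ sites. Central limit theorems for spin chains
are well known \cite{GVV89, KLW15}. We include a proof since we need one inside a sector.

\begin{lem}[Central limit theorem] \label{CLT}
We have $D\to\infty$. For admissible extensive operators $A_1,\dots,A_k$, the moment
$\tau(\widehat{A}_1\cdots\widehat{A}_k)$ converges to the corresponding moment of a centered real
Gaussian vector with covariance \eqref{cov}.
\end{lem}

\begin{proof}
\textbf{Step 1.} Let $\bar\tau(O)$ be the average of the diagonal entries of $O$ over all spin
configurations for type I, and over those with the prescribed magnetization for type II. For
admissible $O$,
\[
\tau(O)=\sum_{\gamma\in\Gamma_L}\overline{\vartheta_L(\gamma)}\,\bar\tau(\gamma O)\Big/
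\sum_{\gamma\in\Gamma_L}\overline{\vartheta_L(\gamma)}\,\bar\tau(\gamma)\;.
\]
We claim that $|\bar\tau(\gamma O)|\le e^{-cL}\|O\|$ for large $L$, for $\gamma\neq1$ and any $O$
supported on at most $L/20$ sites. If $\gamma$ moves no site, then $\bar\tau(\gamma O)=0$. Otherwise
it moves at least $L-2$ sites, so there are at least $L/4$ disjoint pairs $\{n,\gamma(n)\}$ avoiding
the support of $O$. A non-zero diagonal entry requires a prescribed relative sign of the two spins in
each pair. Under $\omega_{m_L}$ these events are independent and have probability at most
$(1+m_L^2)/2$. Conditioning on the magnetization costs a factor of at most $L+1$, which proves the
claim. As $|\Gamma_L|\le8L$, the dimension $D$ grows exponentially. Moreover, we may replace $\tau$ by
$\bar\tau$ in our moments with an exponentially small error.

\medskip
\noindent\textbf{Step 2.} Use words with $\zeta=\sigma^z-m_L$. The value of $\bar\tau$ on a word is
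zero if it contains $\sigma^\pm$, and otherwise it is $e_l\coloneqq\bar\tau(\zeta_1\cdots\zeta_l)$,
with $l$ the number of letters. For type I we have $e_l=0$ for $l\ge1$. For type II, the relations
$\sum_n\zeta_n=0$ and $\zeta^2=1-m_L^2-2m_L\zeta$ give $e_1=0$ and
\begin{equation} \label{rec}
(L-l)\,e_{l+1}=-l\big[(1-m_L^2)\,e_{l-1}-2m_L\,e_l\big]\;.
\end{equation}
Hence $e_l=O(L^{-l/2})$. In addition, one-letter words drop out of $\widehat{A}_i$ for type II, since
$\sigma^\pm$ is not admissible and $\sum_n\zeta_n=0$.

\medskip
\noindent\textbf{Step 3.} Expand the moment as a sum over $k$ words and their positions, and group
the words into clusters of overlapping supports. Suppose there are $t$ clusters, of which $t_1$ are
single words. Then $t\le(k+t_1)/2$, with equality only if all other clusters are pairs. There are
$O(L^t)$ such positions. An isolated word contributes zero or at least two letters $\zeta$, so each
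term is $O(L^{-t_1})$. The total is $O(L^{t-t_1-k/2})$, and only pairings survive in the limit. When
the product of a pair is re-expanded in words, only its constant term survives by Step~2. This is
Wick's formula with covariance \eqref{cov}. The latter is real, symmetric and non-negative, being the
limit of $\tau(\widehat{A}\widehat{B})$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Spectral problem and non-linear differential equations} \label{sec:DYN}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now isolate the properties that will be used. The parameter $\theta$ runs over an open interval
$I$, a dot denotes $\partial_\theta$, and all limits are taken as $L\to\infty$.

\subsection{Gaussian families}

\begin{defi}[Gaussian family] \label{GF}
For each large $L$ let $\sH(\theta)$ and $\sQ(\theta)$ be commuting Hermitian $D\times D$ matrices,
real analytic in $\theta$, with $D\to\infty$. They form a \emph{Gaussian family} if the normalized
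trace of every product of the matrices $\sH,\sQ,\dot\sH,\ddot\sH,\dot\sQ$
\begin{itemize}
\item is bounded uniformly in $L$ and locally uniformly in $\theta$;
\item converges for each $\theta$ to the corresponding moment of a centered real Gaussian vector
$(h,q,v,y,z)$.
\end{itemize}
The covariance is required to be smooth in $\theta$, with $\E h^2=\E q^2=1$, $\E hq=0$ and
$\E v^2>0$. We set
\[
\alpha\coloneqq\E qv\;,\qquad\beta^2\coloneqq\E v^2\;,\qquad\kappa\coloneqq\alpha^2/\beta^2\in[0,1]\;.
\]
\end{defi}

We shall also use two copies of the system, with normalized trace again denoted by $\tau$, and the
operator $\sK\coloneqq\sH\otimes1-1\otimes\sH$. Their moments converge to those of two independent
copies of the Gaussian vector.

\begin{lem} \label{smooth}
A Gaussian family has the following properties.
\begin{enumerate}
\item The variable $h$ is independent of $(q,v)$, and $\E hy=-\beta^2$.
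\item For bounded continuous $f$ and $B\in\{1,\dot\sH,\dot\sH^2,\ddot\sH\}$, the trace
$\tau(f(\sH,\sQ)B)$ converges to the corresponding Gaussian expectation. The same holds for two copies,
with $f$ a function of the four commuting operators and $B\in\{1,\dot\sK,\dot\sK^2\}$.
\item $\|[\sK,\dot\sK]\|_2\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
Integrate $\partial_\theta\tau(\sH^2)=2\tau(\sH\dot\sH)$ and
$\partial_\theta\tau(\sH\dot\sH)=\tau(\dot\sH^2)+\tau(\sH\ddot\sH)$ and pass to the limit. This gives
$\E hv=0$ and $\E hy=-\beta^2$, hence (1). For (2), take $A\in\{\dot\sH,\ddot\sH\}$ and $t\in\R$. Then
$f\mapsto\tau(f(\sH,\sQ)(A+t)^2)$ is a positive measure. Its moments converge to those of a measure
with Gaussian tails, so it converges weakly. Comparing powers of $t$ proves the claim, and the argument
for two copies is identical. Finally, $\|[\sK,\dot\sK]\|_2^2$ is a combination of fourth moments whose
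limits cancel.
\end{proof}

By dominated convergence these limits can be integrated against compactly supported functions of
$\theta$. We shall do so without further comment.

\subsection{Spectral statistics}
Let $\phi$ and $\Phi$ be the standard normal density and distribution function, and put
$c_0\coloneqq\int\phi^2=1/(2\sqrt\pi)$. By Lemma \ref{smooth} the eigenvalues $E_i$ of $\sH$ have
limiting density $\phi$. The \emph{unfolded} levels $D\Phi(E_i)$, listed with multiplicity, therefore
have unit mean spacing. For $s>0$ and a bounded open interval $\Omega$ we define
\begin{align*}
P_L(s,\theta)&\coloneqq D^{-1}\,\#\{\text{spacings between consecutive unfolded levels which are}\le s\}\;,\\
R_L(\Omega,\theta)&\coloneqq D^{-1}\,\#\{(i,j)\colon i\neq j,\ D\Phi(E_i)-D\Phi(E_j)\in\Omega\}\;.
\end{align*}
Their Poisson values are $1-e^{-s}$ and $|\Omega|$.

\subsection{Equations of motion}
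The next statement is a form of the Pechukas-Yukawa equations \cite{Pec83, Yuk85}.

\begin{prop}[Level dynamics] \label{PY}
There is an orthonormal basis $\psi_i(\theta)$, analytic in $\theta$, with $\sH\psi_i=E_i\psi_i$ and
$\sQ\psi_i=q_i\psi_i$. In this basis
\begin{equation} \label{motion}
\dot E_i=\dot\sH_{ii}\;,\qquad\dot q_i=\dot\sQ_{ii}\;,\qquad
\ddot E_i=\ddot\sH_{ii}+2\sum_{j}|(\psi_j,\dot\psi_i)|^2\,(E_i-E_j)\;.
\end{equation}
Consequently, if real numbers $r_i$ satisfy $(r_i-r_j)(E_i-E_j)\ge0$ for all $i,j$, then
\begin{equation} \label{convex}
\sum_ir_i\ddot E_i\ge\sum_ir_i\ddot\sH_{ii}\;.
\end{equation}
\end{prop}

\begin{proof}
By Rellich's theorem \cite[Ch.~II, \S6]{Kat76}, an analytic Hermitian family has an analytic
orthonormal eigenbasis. The projections belonging to distinct analytic eigenvalues of $\sH$ commute
with $\sQ$ outside a discrete set, hence everywhere. We apply the theorem again to $\sQ$ on their
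ranges. Differentiating the eigenvalue equations gives the first two identities and
$\dot\sH_{ji}=(E_i-E_j)(\psi_j,\dot\psi_i)$ for $j\neq i$. Differentiating $\dot E_i=(\psi_i,\dot\sH\psi_i)$
then gives the third. Since $|(\psi_j,\dot\psi_i)|$ is symmetric in $i$ and $j$, \eqref{convex}
follows by symmetrization.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Absence of level repulsion} \label{sec:SPAC}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section and the next we fix a Gaussian family. We write $\av$ for the average over the index
$i$, or over all $D^2$ pairs $(i,j)$.

\subsection{Soft ranks}
The rank of a level jumps at each crossing. We replace it by a Lipschitz function which can only
change while the level lies in a group of closely spaced levels. The construction is the \emph{soft
rank} of Blondel, Teboul, Berthet and Djolonga \cite{BTBD20}.

Fix $0<s<2$ and put $\lambda\coloneqq s\sqrt{\pi/2}$. Let $\Pi\subset\R^D$ be the permutahedron, that
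is, the convex hull of all permutations of $(1/D,2/D,\dots,1)$. We define $r(\theta)\in\Pi$ as the
Euclidean projection of the vector $(E_i(\theta)/\lambda)_i$ onto $\Pi$. It is locally Lipschitz in
$\theta$.

\begin{lem}[Blocks] \label{blocks}
For each $\theta$ the levels are partitioned into blocks of consecutive levels in such a way that:
\begin{enumerate}
\item $(r_i-r_j)(E_i-E_j)\ge0$ for all $i,j$;
\item a block of $n$ levels has diameter at most $\lambda(n-1)/D$;
\item for almost every $\theta$, $\dot r_i=0$ when $i$ is alone in its block, and
$\av\dot r_i\dot E_i=\lambda\av\dot r_i^2$;
\item $\max_i|r_i-\Phi(E_i)|\to0$ for each $\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
Faces of $\Pi$ correspond to ordered partitions $(B_1,B_2,\dots)$ of the indices. Allot to $B_1$ the
lowest $|B_1|$ of the numbers $1/D,\dots,1$, to $B_2$ the next $|B_2|$, and so on. The face consists
of the points whose coordinates in each block form a convex combination of permutations of the
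allotted numbers. Its normal cone consists of the vectors which are constant on blocks and
non-decreasing from block to block.

Take the face containing $r$ in its relative interior. The vector $E-\lambda r$ lies in its normal
cone. Thus both $r$ and $E$ increase strictly from block to block, while $E_i-E_j=\lambda(r_i-r_j)$
inside a block. This proves (1) and (2).

The sum of $r_i$ over a block $B$ is fixed by the face. Therefore, on the set of $\theta$ where a
given face occurs,
\[
r_i=\text{const}+\lambda^{-1}\Big(E_i-|B|^{-1}\sum_{j\in B}E_j\Big)\;,\qquad i\in B\;.
\]
This identity can be differentiated at almost every point of that set, and there are finitely many
faces. So $\lambda\dot r$ is the orthogonal projection of $\dot E$ onto the vectors with zero sum in
each block, which is (3).

Let $\delta_L$ be the uniform distance between $\Phi$ and the empirical distribution function $\Phi_L$
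of the levels. It tends to zero by Lemma \ref{smooth}. By (2) and $\phi\le(2\pi)^{-1/2}$, a block of
size $n$ satisfies $n/D\le(s/2)\,n/D+2\delta_L$. As $s<2$, this gives $n/D\le4\delta_L/(2-s)$. Both
$r_i$ and $\Phi_L(E_i)$ lie in the range allotted to the block of $i$, and (4) follows.
\end{proof}

\subsection{Drift and kinetic energy}
The next lemma says that soft ranks do move, and that they do not move too fast.

\begin{lem} \label{two}
Let $w\in C_c^\infty(I)$, and let $f$ be smooth with $|f|\le1$ and $f'$ bounded. Put
$\mu\coloneqq\E\,qf(q)$. Then
\begin{equation} \label{drift}
\lim\int w\,\av\dot r_if(q_i)\,\dd\theta=c_0\,\mu\int w\,\alpha\,\dd\theta\;.
\end{equation}
If $w\ge0$, then also
\begin{equation} \label{kinetic}
\limsup\int w\,\av\dot r_i^2\,\dd\theta\le\frac{c_0}{\lambda}\int w\,\beta^2\,\dd\theta\;.
\end{equation}
\end{lem}

\begin{proof}
Integration by parts gives
\[
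\int w\,\av\big(\dot r_i-\phi(E_i)\dot E_i\big)f(q_i)\,\dd\theta
=-\int\av\big(r_i-\Phi(E_i)\big)\,\partial_\theta\big(wf(q_i)\big)\,\dd\theta\;.
\]
The right-hand side tends to zero by Lemma \ref{blocks}(4), because $\av|\dot q_i|\le\|\dot\sQ\|_2$.
Moreover,
\[
\av\phi(E_i)f(q_i)\dot E_i=\tau\big(\phi(\sH)f(\sQ)\dot\sH\big)\to\E\phi(h)\;\E\,vf(q)=c_0\,\alpha\mu\;,
\]
which proves \eqref{drift}. Next, Lemma \ref{blocks}(1),(3) and \eqref{convex} give
\[
\lambda\int w\,\av\dot r_i^2\,\dd\theta=\int w\,\av\dot r_i\dot E_i\,\dd\theta
\le-\int\dot w\,\av r_i\dot\sH_{ii}\,\dd\theta-\int w\,\av r_i\ddot\sH_{ii}\,\dd\theta\;.
\]
On the right we may again replace $r_i$ by $\Phi(E_i)$. The first average then tends to
$\E\Phi(h)v=0$, and the second to $\E\Phi(h)y=\E\phi(h)\,\E hy=-c_0\beta^2$.
\end{proof}

\subsection{Small spacings}

\begin{thm}[No level repulsion] \label{spacing}
For every Gaussian family, every $0<s<2$ and every non-negative $w\in C_c^\infty(I)$,
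\begin{equation} \label{main}
\liminf_{L\to\infty}\int w(\theta)\,P_L(s,\theta)\,\dd\theta\ge\frac{s}{9}\int w(\theta)\,\kappa(\theta)\,\dd\theta\;.
\end{equation}
\end{thm}

\begin{proof}
Let $N(\theta)$ be the fraction of levels lying in blocks of size $n\ge2$. By Lemma \ref{blocks}(2)
the $n-1$ unfolded spacings inside such a block add up to at most $(n-1)s/2$. More than half of them,
hence at least $n/2$, are therefore at most $s$. Thus $P_L(s,\theta)\ge N(\theta)/2$.

Let $t(\theta)\coloneqq\lambda\mu\alpha/\beta^2$. The quantity $2t\dot r_if(q_i)-t^2\dot r_i^2$ is at
most $f(q_i)^2\le1$, and for almost every $\theta$ it vanishes when $i$ is alone in its block. Its
average is then at most $N$, and Lemma \ref{two} yields
\[
\liminf\int wN\,\dd\theta\ge c_0\int w\,\Big(2t\mu\alpha-\frac{t^2\beta^2}{\lambda}\Big)\dd\theta
=c_0\lambda\mu^2\int w\,\kappa\,\dd\theta\;.
\]
Letting $f$ approach the sign function we obtain $\mu^2\to2/\pi$, so that
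$c_0\lambda\mu^2/2\to s/(2\sqrt2\,\pi)>s/9$.
\end{proof}

\begin{cor} \label{ae}
For almost every $\theta$ we have $\limsup_LP_L(s,\theta)\ge\kappa(\theta)s/9$ for all $0<s<2$. In
particular, for almost every $\theta$ with $\kappa(\theta)>0$, the spacing distribution does not
converge to a Wigner-Dyson law, nor to any other law giving mass $o(s)$ to $[0,s]$.
\end{cor}

\begin{proof}
Since $P_L\le1$, Fatou's lemma and \eqref{main} give
$\int w\limsup P_L\ge\frac{s}{9}\int w\kappa$ for all $w\ge0$. Apply this to rational $s$ and use
monotonicity in $s$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Pair correlations and level crossings} \label{sec:PAIR}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a pair $(i,j)$ write $k\coloneqq E_i-E_j$ and $p\coloneqq q_i-q_j$. On the Gaussian side let
$(\bar q,\bar v)$ be the difference of two independent copies of $(q,v)$. For
$G\in C_c^\infty(I\times\R^2)$ and $l=1,2$ we put
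\[
M_l(G)\coloneqq\int_I\int_\R\phi(e)^2\;\E\big[\bar v^{\,l}\,G(\theta,e,\bar q)\big]\,\dd e\,\dd\theta\;.
\]

\subsection{Interaction estimate}
The following lemma holds at arbitrarily small scales. Its second part is modeled on the interaction
Morawetz estimates of dispersive equations \cite{CKSTT04, PV09}.

\begin{lem} \label{mor}
Let $\chi_L$ be smooth and non-decreasing, equal to $0$ on $(-\infty,-\varepsilon_L]$ and to $1$ on
$[\varepsilon_L,\infty)$, where $\varepsilon_L\to0$. Then
\begin{align}
\lim\int\av\chi_L'(k)\,\dot k\;G(\theta,E_i,p)\,\dd\theta&=M_1(G)\;,\label{M1}\\
\limsup\int\av\chi_L'(k)\,\dot k^2\,G(\theta,E_i,p)\,\dd\theta&\le M_2(G)\qquad\text{if }G\ge0\;.\label{M2}
\end{align}
\end{lem}

\begin{proof}
Let $\sG\coloneqq G(\theta,\sH\otimes1,\sQ\otimes1-1\otimes\sQ)$. Fourier inversion and Duhamel's
formula give $\|\dot\sG\|_4\le C(1+\|\dot\sH\|_4+\|\dot\sQ\|_4)$. Fix a smooth non-decreasing function
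rising from $0$ to $1$ on $[-1,1]$, and let $\eta_\delta$ be its rescaling to $[-\delta,\delta]$. For
large $L$ the function $\xi\coloneqq\chi_L-\eta_\delta$ is bounded by $1$ and supported in
$[-\delta,\delta]$. Hence $\limsup\|\xi(\sK)\|_2\le\sqrt\delta$ by Lemma \ref{smooth}.

We have $\int\av\xi'(k)\dot k\,G\,\dd\theta=-\int\tau(\xi(\sK)\dot\sG)\,\dd\theta$. So replacing
$\chi_L$ by $\eta_\delta$ in \eqref{M1} costs $O(\sqrt\delta)$ in the limit. After this replacement
the average is $\tau(\eta_\delta'(\sK)\sG\dot\sK)$. By Lemma \ref{smooth} its integral tends to
$M_1(G)$ when $L\to\infty$ and then $\delta\to0$.

For \eqref{M2} set $S(\chi)\coloneqq\int\tau\big(\partial_\theta[\chi(\sK)]\,\sG\,\dot\sK\big)\dd\theta$.
Integration by parts gives
\[
|S(\chi_L)-S(\eta_\delta)|\le\int\|\xi(\sK)\|_2\,\|\dot\sG\dot\sK+\sG\ddot\sK\|_2\,\dd\theta\;,
\]
which is again $O(\sqrt\delta)$ in the limit. Label the vectors $\psi_i\otimes\psi_j$ by single
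indices $a,b$. The usual formula for the derivative of a matrix function gives
\begin{equation} \label{DK}
S(\chi)=\int\frac{1}{D^2}\sum_{a,b}\frac{\chi(k_a)-\chi(k_b)}{k_a-k_b}\;\sG_{bb}\,|\dot\sK_{ab}|^2\,\dd\theta\;,
\end{equation}
the quotient being read as $\chi'(k_b)$ when $k_a=k_b$. For $\chi=\chi_L$ all terms are non-negative,
and those with $a=b$ add up to the integral in \eqref{M2}. For $\chi=\eta_\delta$ the quotient differs
from $\eta_\delta'(k_b)$ by at most $C_\delta|k_a-k_b|$. The integrand of \eqref{DK} is then
\[
\tau\big(\eta_\delta'(\sK)\,\sG\,\dot\sK^2\big)+O\big(C_\delta\|[\sK,\dot\sK]\|_2\,\|\dot\sK\|_2\big)\;.
\]
By Lemma \ref{smooth}, $S(\eta_\delta)\to M_2(G)$ when $L\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Pair correlation}
With $Z$ a standard normal variable we define
\[
\varrho(\kappa)\coloneqq\E\,\frac{\kappa Z^2}{\kappa Z^2+1-\kappa}\;.
\]
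Then $\varrho(1)=1$ and $\varrho(\kappa)>0$ for $\kappa>0$. Bounding $\phi$ by its maximum gives
\begin{equation} \label{rho}
1-\varrho(\kappa)\le\sqrt{\pi(1-\kappa)/(2\kappa)}\;.
\end{equation}

\begin{thm}[Pair correlation] \label{pair}
For every Gaussian family, every bounded open interval $\Omega$ and every non-negative
$w\in C_c^\infty(I)$,
\[
\liminf_{L\to\infty}\int w(\theta)\,R_L(\Omega,\theta)\,\dd\theta\ge|\Omega|\int w(\theta)\,\varrho(\kappa(\theta))\,\dd\theta\;.
\]
\end{thm}

\begin{proof}
Let $u,f\in C_c^\infty(\R)$ be non-negative with $\int f=1$, and take
$\chi_L(k)\coloneqq\int_{-\infty}^{Dk}f$. Let $g(\theta,p)$ be smooth and vanish for large $|p|$. As
$\dot k=0$ for $i=j$, we have $\mathbf{1}_{i\neq j}\ge2\dot kg-\dot k^2g^2$. We apply \eqref{M1} to
$G=wug$ and \eqref{M2} to $G=wug^2$, and obtain
\begin{equation} \label{local}
\liminf\int\frac{w}{D}\sum_{i\neq j}u(E_i)f\big(D(E_i-E_j)\big)\dd\theta
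\ge\int u\phi^2\;\int w\,\E\big[2\bar v\,g(\theta,\bar q)-\bar v^2g(\theta,\bar q)^2\big]\dd\theta\;.
\end{equation}
Now $\E[\bar v\,|\,\bar q]=\alpha\bar q$ and
$\E[\bar v^2\,|\,\bar q]=\alpha^2\bar q^2+2(\beta^2-\alpha^2)$. Choose $g$ equal to
$\alpha p/\big(\alpha^2p^2+2(\beta^2-\alpha^2)+\varepsilon\big)$ times a cutoff, then remove the
cutoff and let $\varepsilon\to0$. Since $\bar q$ has variance $2$, the expectation in \eqref{local}
tends to $\varrho(\kappa)$, staying in $[0,1]$. For general $f\ge0$ the bound is multiplied by
$\int f$.

It remains to unfold. Fix a compact interval $\Omega_0\subset\Omega$. Take finitely many $u_l\ge0$
with $\sum u_l\le1$, supported near points $e_l$, and take $0\le f_l\le1$ supported in
$\Omega_0/\phi(e_l)$. If the supports of the $u_l$ are small and $L$ is large, then
$u_l(E_i)f_l(D(E_i-E_j))\neq0$ implies $D\Phi(E_i)-D\Phi(E_j)\in\Omega$. Summing \eqref{local} over $l$
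proves the theorem with $\sum_l\int f_l\int u_l\phi^2$ in place of $|\Omega|$. This sum can be made
arbitrarily close to $|\Omega|\int\phi=|\Omega|$.
\end{proof}

\subsection{Exact crossings}

\begin{thm}[Level crossings] \label{cross}
Let $I_0\subset I$ be an open interval. Let $C_L$ be the total number of sign changes in $I_0$ of the
analytic functions $E_i-E_j$, $i<j$. Then
\[
\liminf_{L\to\infty}\frac{C_L}{D^2}\ge\frac{1}{2\pi}\int_{I_0}|\alpha|\,\dd\theta\;.
\]
\end{thm}

\begin{proof}
The proof of \eqref{M1} also applies to $\chi_L=\mathbf{1}_{(0,\infty)}$, with $\chi_L'(k)\dot k$ read
as the distribution $\partial_\theta\chi_L(k)$. The latter is a sum of masses $\pm1$ at the sign
changes of $k$. Hence $\liminf2C_L/D^2\ge M_1(G)$ whenever $|G|\le1$ and $G$ is supported in
$I_0\times\R^2$. Let $G$ approach $\mathrm{sign}(\alpha p)$ and use $c_0\,\E|\bar q|=1/\pi$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
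\section{Level statistics in the six-vertex model} \label{sec:6V}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We return to a sequence of symmetry sectors. The statistics of a Hamiltonian $H$ are those of
$\sH\coloneqq\widehat{H}/|H|_m$ restricted to the sector. We write
$A^\perp\coloneqq A-\langle A,H\rangle H/|H|_m^2$.

\begin{thm}[One charge is enough] \label{crit}
Let $H(\theta)$, $Q(\theta)$ and $X(\theta)$ be admissible extensive operators whose densities are
analytic in $\theta$ and of bounded range. Assume that $[H,Q]=0$, $|H|_m>0$ and
$\langle\dot H^\perp,Q^\perp\rangle\neq0$ on $I$. Then Theorems \ref{spacing}, \ref{pair}, \ref{cross}
and Corollary \ref{ae} hold for $H$ with
\begin{equation} \label{kappa}
\alpha=\frac{\langle\dot H^\perp,Q^\perp\rangle}{|H|_m\,|Q^\perp|_m}\neq0\;,\qquad
\kappa=\frac{\langle\dot H^\perp,Q^\perp\rangle^2}{\big|(\dot H+\ii[X,H])^\perp\big|_m^2\;|Q^\perp|_m^2}>0\;.
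\end{equation}
\end{thm}

\begin{proof}
Let first $X=0$ and put $\sQ\coloneqq\widehat{Q^\perp}/|Q^\perp|_m$. The matrices $\sH$, $\sQ$ and
their derivatives are linear combinations, with analytic coefficients, of finitely many fixed
operators $\widehat{A}$. By Lemma \ref{CLT} they form a Gaussian family, in which $v$ corresponds to
$\dot H^\perp/|H|_m$.

For general $X$, conjugate $\sH$ and $\sQ$ by a unitary solution of $\dot U=\ii UX$. This preserves
the spectra and replaces $\partial_\theta$ by $\partial_\theta+\ii[X,\cdot\,]$ in all moments. The
operator $\ii[X,A]$ is admissible and extensive whenever $A$ is, and $\omega_{m_L}$ vanishes on it.
Hence Lemma \ref{CLT} still applies. Finally, $\ii[X,H]$ is orthogonal to $H$ and $Q$ by cyclicity of
$\tau$, so $\alpha$ is unchanged.
\end{proof}

The operator $X$ only serves to improve the constant. In what follows we use
\[
\mathfrak{t}_{n,n'}\coloneqq\sigma^x_n\sigma^x_{n'}+\sigma^y_n\sigma^y_{n'}\;,\qquad
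\mathfrak{j}_{n,n'}\coloneqq\sigma^x_n\sigma^y_{n'}-\sigma^y_n\sigma^x_{n'}\;,\qquad
V\coloneqq\sum_n\sigma^z_n\sigma^z_{n+1}\;.
\]

\subsection{Varying the anisotropy}

\begin{thm}[XXZ and XYZ chains] \label{XXZ}
Take the XXZ chain with $\theta=\Delta$ in any sequence of sectors of type II. The conclusions of
Theorem \ref{crit} hold on every interval avoiding a finite set of values of $\Delta$. In particular,
for almost every $\Delta\in\R$ the level spacings do not converge to a Wigner-Dyson law. For $m=0$ the
finite set is $\{0,\pm1\}$ and one can take
\begin{equation} \label{kXXZ}
\kappa=\frac{2\Delta^2(1-\Delta^2)^2}{4+26\Delta^2+11\Delta^4+4\Delta^6}\;.
\end{equation}
For any $m$ and large $|\Delta|$ one can take $\kappa=1-O(\Delta^{-2})$, so that
$\varrho(\kappa)=1-O(1/|\Delta|)$.

For the XYZ chain with fixed $J_x,J_y\neq0$ and $\theta=J_z$, in sectors of type I, the conclusions of
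Theorem \ref{crit} hold on every interval avoiding three values of $J_z$.
\end{thm}

\begin{proof}
We take $Q=Q_4$, and we have $\dot H=V$. For $m=0$ the translation sums of the distinct Pauli strings
in \eqref{ham} and \eqref{Q4} are orthonormal. The nearest-neighbor part of $Q_4$ equals
$\sum_{n,a}J_a^3\sigma^a_n\sigma^a_{n+1}$ modulo $H$, so
\[
\langle V^\perp,Q_4^\perp\rangle=\frac{J_z\big[J_z^2(J_x^2+J_y^2)-J_x^4-J_y^4\big]}{J_x^2+J_y^2+J_z^2}\;.
\]
This has three zeros, which settles the XYZ chain and the XXZ chain with $m=0$. In the latter case
\[
|V^\perp|_0^2=\frac{2}{2+\Delta^2}\;,\qquad
|Q_4^\perp|_0^2=\big[2(1+\Delta^2)^2+4\Delta^2\big]+3\Delta^2+\frac{2\Delta^2(1-\Delta^2)^2}{2+\Delta^2}\;,
\]
the three terms corresponding to those of \eqref{Q4}. Then \eqref{kappa} with $X=0$ gives
\eqref{kXXZ}.

For general $m$ put $A\coloneqq\sum_n\mathfrak{t}_{n,n+1}$,
$B\coloneqq\sum_n\sigma^z_{n-1}\mathfrak{t}_{n,n+1}\sigma^z_{n+2}$ and
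\[
X\coloneqq\frac{1}{8\Delta^2}\sum_n(\sigma^z_{n-1}-\sigma^z_{n+2})\,\mathfrak{j}_{n,n+1}\;.
\]
These operators are admissible. From
$[\mathfrak{j}_{n,n+1},V]=-2\ii(\sigma^z_{n-1}-\sigma^z_{n+2})\mathfrak{t}_{n,n+1}$ we find
$\ii[X,V]=(A-B)/(2\Delta^2)$. As $H=A+\Delta V$, it follows that
\[
V+\ii[X,H]=\frac{H}{\Delta}-\frac{A+B}{2\Delta}+O(\Delta^{-2})\;,\qquad
Q_4=-\Delta^2(A+B)+O(\Delta)\;.
\]
Here $H/\Delta=V+O(1/\Delta)$, $|V|_m>0$ and $\langle A+B,V\rangle=0$. Also $|A+B|_m>0$, because
$\langle A,A+B\rangle=2(1-m^4)$. The two vectors in the denominator of $\kappa$ are therefore parallel
up to an angle $O(1/|\Delta|)$. Thus $\kappa=1-O(\Delta^{-2})$, and \eqref{rho} bounds $\varrho$. In
particular the rational function $\langle V^\perp,Q_4^\perp\rangle$ of $\Delta$ is not identically
zero, so it has finitely many zeros.
\end{proof}

\subsection{Varying the boundary twist}
The anisotropy can be kept fixed if we introduce a flux. The Hamiltonian
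\begin{equation} \label{flux}
H(\theta)\coloneqq\sum_n\big(\cos\theta\;\mathfrak{t}_{n,n+1}+\sin\theta\;\mathfrak{j}_{n,n+1}\big)+\Delta V
\end{equation}
is unitarily equivalent to the XXZ chain with a diagonal boundary twist of angle $L\theta$.

\begin{thm}[Fixed anisotropy] \label{twist}
Let $\Delta\neq0$, and take sectors of fixed momentum and magnetization with $m\neq0$. The conclusions
of Theorem \ref{crit} hold for \eqref{flux} on $I=\R$ with
\[
\kappa=\frac{4\Delta^2m^2}{1+2\Delta^2(1+m^2)}\;.
\]
This includes the isotropic Heisenberg chain $\Delta=1$.
\end{thm}

\begin{proof}
On the infinite chain, rotate the spin at site $n$ about the $z$-axis by the angle $n\theta$, in the
direction which maps the density of $H(0)$ to that of $H(\theta)$. Let $Q(\theta)$ be the image of
$Q_3$. The relation $[H,Q]=0$ is a local identity, so it persists. The rotation also preserves
\eqref{cov}, and it suffices to compute at $\theta=0$. There $\dot H=\sum_n\mathfrak{j}_{n,n+1}$ and
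\[
Q_3=\sum_n\big[\sigma^z_{n+1}\,\mathfrak{j}_{n,n+2}-\Delta(\sigma^z_{n-1}+\sigma^z_{n+2})\,\mathfrak{j}_{n,n+1}\big]\;.
\]
Both matrices are imaginary, hence orthogonal to the real matrix $H(0)$. Terms flipping different pairs
of spins are orthogonal, and $\omega_m(\mathfrak{j}^2)=2(1-m^2)$. In units of $2(1-m^2)$ we thus find
$|\dot H|_m^2=1$, $\langle\dot H,Q_3\rangle=-2\Delta m$ and $|Q_3|_m^2=1+2\Delta^2(1+m^2)$.
\end{proof}

\begin{rema}
The last computation is the one by which Zotos, Naef and Prelov\v{s}ek \cite{ZNP97} bounded the spin
Drude weight from below.
\end{rema}

\subsection{Varying the spectral parameter}
We finally turn to the transfer matrix \eqref{tmat} itself. Its eigenvalues $\Lambda(x)$ are complex,
and we study the numbers $\log|\Lambda(x)|$. They are the eigenvalues of
$\mathcal{H}(x)\coloneqq\frac12\log\big(\T(x)^\dagger\T(x)\big)$, which is admissible. Here the
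derivative $\partial_x\mathcal{H}$ is itself conserved, but it is no longer of finite range.

We use L\"uscher's locality theorem \cite{Lus76}: for $L>2l+2$, the coefficient of $x^l$ in
$\log\big(\T(0)^{-1}\T(x)\big)$ is the sum of the translates of an $L$-independent density on $l+1$
consecutive sites. That density is given by the Baker-Campbell-Hausdorff expansion of the ordered
product of the matrices $\mathcal{R}(0)\mathcal{R}(x)$ over successive bonds. We denote by $H_l$ the
Hermitian part of this coefficient.

\begin{lem} \label{quasi}
Consider sectors of type II with $m_L=0$. There is $C=C(\Delta)$ such that, for large $L$ and real
$|x|<1/C$, we have $\mathcal{H}(x)=\sum_{l\ge1}x^lH_l$. Moreover, for each even $k$ there is $C_k$ with
$\|\widehat{H}_l\|_k\le C_k\,l\,C^l$ for all $l$ and all large $L$.
\end{lem}

\begin{proof}
\textbf{Step 1.} Give each site its own spectral parameter and consider
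\[
\mathrm{tr}_0\big[\mathcal{R}_{01}(x_1)\cdots\mathcal{R}_{0L}(x_L)\big]\;
\mathrm{tr}_0\big[\mathcal{R}_{0L}(x_L)^{-1}\cdots\mathcal{R}_{01}(x_1)^{-1}\big]-1\;.
\]
This is analytic and of norm at most $C^L$ on a polydisc of fixed radius. If $x_n=0$, the first trace
equals $\mathcal{R}_{n,n+1}\cdots\mathcal{R}_{nL}\mathcal{R}_{n1}\cdots\mathcal{R}_{n,n-1}$ and the
second is its inverse. So the expression is divisible by $x_1\cdots x_L$. By Schwarz's lemma it has
norm at most $(C|x|)^L$ when all $x_n=x$, with a larger $C$.

Hence no eigenvalue $\Lambda(x)$ vanishes in a disc independent of $L$. In that disc
$\log(\Lambda(x)/\Lambda(0))$ is analytic with real part at most $CL$. By the Borel-Carath\'eodory
inequality its $l$-th Taylor coefficient is at most $LC^l$ in modulus. This proves the expansion and
the operator norm bound $\|H_l\|\le LC^l$. For $l\ge\sqrt L$ the latter already gives
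$\|\widehat{H}_l\|\le2lC^l$.

\medskip
\noindent\textbf{Step 2.} Apply the norm bound on a chain of length $2l+L_0$, with $L_0$ a large even
constant. It bounds the coefficient of each Pauli string in $H_l$, and there are at most $4^{l+1}$
strings up to translation. So the absolute values of the coefficients of the density add up to at most
$C^l$, after enlarging $C$. One-letter strings do not occur, since $H_l$ commutes with $F^x$ and
$\sum_n\sigma^z_n$.

For $l<\sqrt L$ we now repeat the proof of Lemma \ref{CLT} for $\tau(\widehat{H}_l^k)$, forming
clusters from windows of $l+1$ sites. Its first step applies because $k(l+1)\le L/20$. The number of
positions with $t$ clusters is at most $C_kL^tl^k$. If $t_1$ of the clusters are single strings, then
$\bar\tau$ of the product is zero or has modulus $|e_n|$ for some $2t_1\le n\le L/20$. By \eqref{rec}
with $m_L=0$, the odd $e_n$ vanish and the even $|e_n|$ decrease in this range. Thus
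$|e_n|\le C_kL^{-t_1}$, and $t\le(k+t_1)/2$ gives the claim.
\end{proof}

\begin{thm}[Transfer matrix] \label{TMthm}
For every $\Delta\in\R$ there is $x_0>0$ with the following property. In any sequence of sectors of
zero magnetization, for non-negative $w\in C_c^\infty(0,x_0)$ with $\int w=1$, the numbers
$\log|\Lambda(x)|$ satisfy
\[
\liminf_{L\to\infty}\int w(x)\,R_L(\Omega,x)\,\dd x\ge|\Omega|\;,\qquad
\liminf_{L\to\infty}\int w(x)\,P_L(s,x)\,\dd x\ge\frac{s}{9}
\]
for every bounded open interval $\Omega$ and every $0<s<2$.
\end{thm}

\begin{proof}
By Lemma \ref{quasi} the series $\sum_lx^l\widehat{H}_l$ and its derivatives converge in every norm
$\|\cdot\|_k$, uniformly in $L$ and locally uniformly in $|x|<1/C$. By H\"older's inequality Lemma
\ref{CLT} therefore extends to $\mathcal{H}(x)$ and its derivatives, with covariances analytic in $x$.

Suppose the Gram determinant of $\mathcal{H}$ and $\partial_x\mathcal{H}$ vanished identically. Then
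the direction of $\mathcal{H}(x)$ would be constant, and every $H_l$ would be proportional to $H_1$
modulo constants. But $H_1=\frac12\sum_n\mathfrak{h}_n+\text{const}$, while the part of $H_3$ of range
four is $\frac1{24}\sum_n[\mathfrak{h}_n,[\mathfrak{h}_{n+1},\mathfrak{h}_{n+2}]]$, which is non-zero
by \eqref{triple}. Hence the determinant is positive on some interval $(0,x_0)$.

On that interval we take $Q=\partial_x\mathcal{H}$, which commutes with $\mathcal{H}$ by
Section~\ref{sec:TM}. Normalizing as in Theorem \ref{crit} we obtain a Gaussian family with $v$
proportional to $q$. Thus $\kappa=1$, and Theorems \ref{spacing} and \ref{pair} apply.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Concluding remarks} \label{sec:CONCL}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We have shown that one conserved charge, combined with the differential equations for the spectrum,
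controls the six-vertex model and its spin chains at the exponentially small scale of the level
spacing. The Yang-Baxter structure enters only to supply that charge. Read in the opposite direction,
Theorem \ref{crit} gives a partial justification of the usual numerical test of integrability. If a
family of local Hamiltonians has Wigner-Dyson spacings on a set of parameters of positive measure, then
no analytic family of admissible local conserved charges can be correlated with $\dot H^\perp$.

Three questions remain open. The first is the matching upper bound. It cannot follow from Definition
\ref{GF}, which is unaffected by repeating every level twice, so it requires excluding hidden
degeneracies. The second is to remove the average over $\theta$ and the exceptional null set in
Corollary \ref{ae}. The third is to reach the constant $\varrho=1$ for the XXZ Hamiltonian at finite
$\Delta$. Formula \eqref{kappa} suggests that this amounts to saturating Mazur's bound for
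$\partial_\Delta H$, for which we expect the charges of the fused transfer matrices to be needed.

\appendix

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Charges $Q_3$ and $Q_4$} \label{app:Q}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The densities of the conserved charges of \eqref{ham} are generated by repeated commutation with the
formal boost operator $\mathcal{B}\coloneqq\sum_nn\,\mathfrak{h}_n$ \cite{GM95}. With
$\mathfrak{c}_n\coloneqq[\mathfrak{h}_n,\mathfrak{h}_{n+1}]$, the first step gives
$[H,\mathcal{B}]=\sum_n\mathfrak{c}_n=2\ii\,Q_3$. The Pauli algebra yields
\[
[\mathfrak{h}_n,\mathfrak{c}_n]=4\mathfrak{g}_{n+1}-8\mathfrak{s}_n\;,\qquad
[\mathfrak{h}_{n+1},\mathfrak{c}_n]=8\mathfrak{s}_n-4\mathfrak{g}_n\;,
\]
and
\begin{equation} \label{triple}
[\mathfrak{h}_n,\mathfrak{c}_{n+1}]=-[\mathfrak{h}_{n+2},\mathfrak{c}_n]
=-4\sum_{a,b,c,d,e}J_dJ_aJ_b\,\epsilon_{dae}\epsilon_{abc}\,
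\sigma^d_n\sigma^e_{n+1}\sigma^c_{n+2}\sigma^b_{n+3}\;.
\end{equation}
Therefore
\[
\Big[\mathcal{B},\sum_n\mathfrak{c}_n\Big]
=\sum_n\big(-2[\mathfrak{h}_n,\mathfrak{c}_{n+1}]+8\mathfrak{s}_n-8\mathfrak{g}_n\big)=8\,Q_4\;.
\]

\end{document}
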